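\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{parts}{\begin{itemize}}{\end{itemize}}
\newcommand{\Part}[1]{\item[\upshape#1]}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\bar{\QQ}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\hhat}{\hat h}
\newcommand{\qhat}{\hat q}
\newcommand{\Xt}{\tilde X}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Nef canonical heights and int-amplified endomorphisms]
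{Nef canonical heights and arithmetic degrees on varieties with an int-amplified endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X/\Qbar$ be a $\QQ$-factorial klt projective variety that admits an int-amplified endomorphism, and let $f$ be an arbitrary surjective endomorphism of $X$, of dynamical degree $\delta_f$. Let $D$ be a nonzero nef class with $f^*D=\lambda D$ and $\lambda>\sqrt{\delta_f}$. We prove that the zeros of bounded degree of the canonical height $\hhat_D$ are not Zariski dense. If $D$ is rational, we show that $\hhat_D(x)\ge0$, with equality exactly when $D$ is numerically trivial on the orbit closure of $x$. The bound $\sqrt{\delta_f}$ is sharp. As an application, we prove the Kawaguchi--Silverman conjecture, the small arithmetic non-density conjecture, and Shibata's conjecture for every surjective endomorphism of $X$.
\end{abstract}

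\maketitle

\section*{Introduction}

Let $X/\Qbar$ be a normal projective variety, let $h_X\ge1$ be a Weil height for an ample divisor, and let $f:X\to X$ be a surjective morphism. The \emph{dynamical degree} $\delta_f$ is the spectral radius of $f^*$ on the real N\'eron--Severi space $N^1(X)$, and there is an integer $\ell_f\ge0$ such that $\|(f^*)^n\|\asymp n^{\ell_f}\delta_f^n$. Kawaguchi and Silverman~\cite{KS1} proved that the \emph{arithmetic degree}
\[
  \alpha_f(x)=\lim_{n\to\infty}h_X\bigl(f^n(x)\bigr)^{1/n}
\]
exists for every $x\in X(\Qbar)$. It is at most $\delta_f$, and one expects that only special orbits grow more slowly than $\|(f^*)^n\|$. Here are three successively stronger forms of this expectation. The degree of a point is taken over a fixed number field of definition of $X$ and $f$.

\begin{conjecture}
\label{conj:main}
Suppose that $\delta_f>1$, and let $d\ge1$.
\begin{parts}
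\Part{(a)} \textup{(Kawaguchi--Silverman \cite{KS1,KS2})}
A point $x$ with Zariski dense orbit satisfies $\alpha_f(x)=\delta_f$.
\Part{(b)} \textup{(Matsuzawa--Meng--Shibata--Zhang \cite{MMSZ})}
The points of degree at most $d$ with $\alpha_f(x)<\delta_f$ are not Zariski dense.
\Part{(c)} \textup{(Shibata \cite{Shi})}
The points of degree at most $d$ with
\[
  \liminf_{n\to\infty}\frac{h_X\bigl(f^n(x)\bigr)}{n^{\ell_f}\delta_f^n}=0
\]
are not Zariski dense.\footnote{Shibata considers smooth $X$ and points over a fixed number field, and he uses the least exponent for which all of these ratios are bounded. Theorem~\ref{thm:A} shows that in our setting his exponent is $\ell_f$.}
\end{parts}
\end{conjecture}

A surjective endomorphism $\eta$ is \emph{int-amplified} if $\eta^*H-H$ is ample for some ample divisor $H$. We work with the following class of varieties:
\[
  \text{$X$ is $\QQ$-factorial and klt, and has an int-amplified endomorphism.}
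  \tag{$*$}
\]
It contains every smooth projective variety with a polarized endomorphism, in particular every abelian variety, as well as $\QQ$-factorial projective toric varieties and split projective bundles over abelian varieties. The map $f$ that we study need not be int-amplified itself.

\begin{theorem}
\label{thm:A}
Let $X$ satisfy $(*)$, and let $f$ be a surjective endomorphism of $X$ with $\delta_f>1$. Then $h_X\bigl(f^n(x)\bigr)\ll n^{\ell_f}\delta_f^n$ for every $x$. Further, for every $d\ge1$ there is a closed set $Z_d\subsetneq X$ with $f(Z_d)\subset Z_d$ such that
\[
  h_X\bigl(f^n(x)\bigr)\asymp n^{\ell_f}\delta_f^n
\]
for every point $x\notin Z_d$ of degree at most $d$. \textup{(}The implied constants depend on $x$.\textup{)} Hence all three parts of Conjecture~$\ref{conj:main}$ hold for $f$.
\end{theorem}

We deduce Theorem~\ref{thm:A} from a result on canonical heights. If a class $D\in N^1(X)$ satisfies
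\begin{equation}
  \label{eqn:eigen}
  f^*D=\lambda D\qquad\text{with}\quad\lambda>\sqrt{\delta_f},
\end{equation}
then by \cite[Theorem~5]{KS2} the limit
\[
  \hhat_D(x)=\lim_{n\to\infty}\lambda^{-n}h_D\bigl(f^n(x)\bigr)
\]
exists. Kawaguchi and Silverman~\cite{KS1} asked for a description of the zeros of $\hhat_D$ when $D$ is nef but not ample, and they found it for abelian varieties. Our two main results address this question for the class $(*)$, over the whole range~\eqref{eqn:eigen} of eigenvalues.

\begin{theorem}
\label{thm:B}
Let $X$ satisfy $(*)$, let $f$ be a surjective endomorphism of $X$, and let $D\in N^1(X)$ be a nonzero nef class satisfying~\eqref{eqn:eigen}.
\begin{parts}
\Part{(a)} We have $\hhat_D\ge0$ on a nonempty Zariski open subset of $X$.
\Part{(b)} For every $d\ge1$, the zeros of $\hhat_D$ of degree at most $d$ are not Zariski dense.
\end{parts}
In particular, $\hhat_D(x)>0$ if the orbit of $x$ is Zariski dense.
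\end{theorem}

\begin{theorem}
\label{thm:C}
In the setting of Theorem~$\ref{thm:B}$, assume either that $D$ is a rational class, or that no positive power of $\lambda$ is an integer. Then $\hhat_D(x)\ge0$ for every $x\in X(\Qbar)$, and
\[
  \hhat_D(x)=0\quad\Longleftrightarrow\quad
  \text{$D$ is numerically trivial on $\overline{\Ocal_f(x)}$,}
\]
where $\overline{\Ocal_f(x)}$ is the Zariski closure of the forward orbit of $x$.
\end{theorem}

Some remarks on these statements follow, and then an outline of the paper.

\begin{remark}
Conjecture~\ref{conj:main}(a) is known for isogenies of abelian varieties~\cite{KS1}, for surfaces~\cite{MSS,MZ2}, and for Mori dream spaces~\cite{Mat}. Within the class $(*)$, Matsuzawa and Yoshikawa~\cite{MY} proved it for smooth rationally connected varieties. Meng and Zhang~\cite{MZ2} reduced it, by an equivariant minimal model program, to certain Mori fiber spaces with totally invariant ramification divisor, which they call Case~TIR. For earlier cases of (b) and (c), see \cite{MMSZ,Shi}. Those papers are concerned with the largest eigenvalue $\lambda=\delta_f$.
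\end{remark}

\begin{remark}
The inequality in~\eqref{eqn:eigen} is usually imposed only to make the limit converge. It turns out to be the exact threshold for Theorems~\ref{thm:B} and~\ref{thm:C}. Both fail at $\lambda=\sqrt{\delta_f}$ on a smooth ruled surface, even though $f^*D$ and $\lambda D$ are linearly equivalent there, so that $\hhat_D$ still exists. The example comes from the deficient points of Jacquinot and Ribet~\cite{JR}, whose heights were studied by Bertrand~\cite{Ber}.
\end{remark}

\begin{remark}
We do not prove Conjecture~\ref{conj:main} for all projective varieties. In particular, our method says nothing about automorphisms of varieties outside the class $(*)$. Also, for an irrational class $D$ whose eigenvalue has an integer power, we obtain Theorem~\ref{thm:B} but not the pointwise description in Theorem~\ref{thm:C}.
\end{remark}

\begin{remark}
The proofs start from Yoshikawa's theorem~\cite{Yos} that a cover of $X$ is of Fano type over an abelian variety. We apply generic vanishing theory to the direct images of multiples of $D$. Either $D$ dominates a nef class from an abelian variety, where the theorem of Kawaguchi and Silverman applies, or the direct images are homogeneous bundles. In the second case, the inequality $\lambda>\sqrt{\delta_f}$ forces their characters to be torsion, and the dynamics rules out unipotent Jordan blocks (Lemma~\ref{lem:torsion}). Two auxiliary ideas are borrowed. Vanishing theorems are derived from an endomorphism as in \cite{Fuj,KT}, and a nef class is decomposed by adding multiples of $K_X$ as in work on numerical nonvanishing, for example~\cite{HL}.
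\end{remark}

In Section~\ref{sec:notation} we fix notation and state the results that we quote. Section~\ref{sec:criteria} gives criteria for the conclusion of Theorem~\ref{thm:B}, and Section~\ref{sec:images} contains two lemmas on direct images. In Section~\ref{sec:rational} we treat rational classes and prove Theorem~\ref{thm:C}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:real} and Theorem~\ref{thm:A} in Section~\ref{sec:degrees}. The example at $\lambda=\sqrt{\delta_f}$ is in Section~\ref{sec:example}.

\section{Definitions and notation}
\label{sec:notation}

Varieties are integral, projective, and defined over $\Qbar$. Endomorphisms are surjective morphisms, hence finite; on an abelian variety they need not fix the origin. We use the following notation:
\begin{itemize}
\item[$\equiv$] numerical equivalence.
\item[$N^1(X)$] the space of $\RR$-Cartier divisors modulo $\equiv$.
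\item[{$[k]$}] multiplication by $k$ on an abelian variety.
\item[$\qhat_N$] the quadratic part of the N\'eron--Tate height for a class $N$ on an abelian variety.
\end{itemize}
A class is \emph{effective} if it is a nonnegative real combination of classes of effective Cartier divisors. An \emph{eigenclass} is a class satisfying~\eqref{eqn:eigen}. An endomorphism $\varphi$ is \emph{$q$-polarized} if $\varphi^*H\equiv qH$ with $H$ ample and $q>1$; then $\delta_\varphi=q$.

On a normal variety we have the standard estimates
\begin{align}
  h_D&=O\bigl(\sqrt{h_X}\bigr)&&\text{if $D\equiv0$,}
  \label{eqn:neron}\\
  h_X\bigl(f^n(x)\bigr)&=O\bigl((\delta_f+\epsilon)^n\bigr)
  &&\text{for fixed $x$ and $\epsilon>0$;}
  \label{eqn:upper}
\end{align}
see \cite{KS1,KS2}. So $\hhat_D$ depends only on the class $D$, it is linear on each eigenspace, and $\hhat_D\circ f=\lambda\hhat_D$. Replacing $f$ by an iterate changes neither $\hhat_D$ nor the validity of~\eqref{eqn:eigen}. If $\psi:X\to X'$ is surjective and $\psi\circ f=f'\circ\psi$, then $\delta_{f'}\le\delta_f$, with equality when $\psi$ is generically finite, and $\hhat_{\psi^*D'}=\hhat_{D'}\circ\psi$. For an endomorphism $g$ of an abelian variety, the spectral radius of $g^*$ on $H^1$ is $\sqrt{\delta_g}$.

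\begin{theorem}[Meng \cite{Meng}, Meng--Zhang \cite{MZ1}, Yoshikawa \cite{Yos}]
\label{thm:structure}
Let $Z$ be a normal variety with an int-amplified endomorphism, and let $X$ satisfy $(*)$.
\begin{parts}
\Part{(a)} The Albanese morphism $p:Z\to S$ is surjective and equidimensional, and $p_*\Ocal_Z=\Ocal_S$. Being int-amplified passes to normal equivariant images, and is invariant under generically finite equivariant maps.
\Part{(b)} The class $-K_X$ is effective.
\Part{(c)} There are finitely many $K_X$-negative extremal rays. Every endomorphism of $X$ has an iterate that fixes each of them, descends to its contraction, and induces a morphism on its flip when the contraction is small.
\Part{(d)} There is a finite cover $\Xt\to X$, \'etale in codimension one, such that $\Xt$ is of Fano type over its Albanese variety $A$. Every endomorphism of $X$ has an iterate that lifts to $\Xt$.
\end{parts}
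\end{theorem}

We write $\pi:\Xt\to A$ for the Albanese morphism. Fano type means that there is a klt pair $(\Xt,\Delta)$ with $-(K_{\Xt}+\Delta)$ ample over $A$. By the cone, base point free, and vanishing theorems, the cone $\overline{NE}(\Xt/A)$ is then rational polyhedral, a $\pi$-nef line bundle is $\pi$-semiample and has no higher direct images, and a $\pi$-numerically trivial line bundle or class is pulled back from $A$.

\begin{definition}
A vector bundle $W$ on an abelian variety $S$ is \emph{homogeneous} if it is an iterated extension of line bundles in $\Pic^0(S)$. These line bundles are its \emph{characters}. We write $\ell(W)+1$ for the least length of a filtration of $W$ whose quotients are direct sums of characters.
\end{definition}

Homogeneous bundles are closed under kernels, cokernels, and tensor products, and $\ell(W\otimes W')\le\ell(W)+\ell(W')$. There are no nonsplit extensions between distinct characters, so each character of $W$ is both a subbundle and a quotient of $W$. A nef vector bundle on $S$ with numerically trivial determinant is homogeneous \cite[Theorem~1.18]{DPS}.

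\begin{theorem}
\label{thm:gv}
Let $W$ be a coherent sheaf on an abelian variety $S$, and let $V^0(W)$ be the closed set of $P\in\Pic^0(S)$ with $H^0(S,W\otimes P)\ne0$.
\begin{parts}
\Part{(a)} Suppose that $H^i(S,[k]^*W\otimes M)=0$ for all $i,k\ge1$ and all ample line bundles $M$. Then $W$ is nef. If also $V^0(W)$ is finite, then $W$ is a homogeneous bundle.
\Part{(b)} Suppose that $V^0(W)=\Pic^0(S)$, and let $H$ be ample. Then $H^0(S,[k]^*W\otimes H^{-1})\ne0$ for all large $k$.
\end{parts}
\end{theorem}

\begin{proof}
(a) Every isogeny divides some $[k]$, so by Hacon's criterion $W$ is a GV-sheaf \cite{Hac,PP1}. Such a sheaf is nef \cite[Theorem~4.1]{PP2}, and all of its cohomological support loci lie in $V^0(W)$ \cite{Hac,PP1}. If $V^0(W)$ is finite, then the Fourier--Mukai transform of $W$ has finite support, so $W$ is homogeneous~\cite{Muk}.

(b) This is the continuity at $0$ of the cohomological rank function $t\mapsto h^0_W(tH)$, applied at $t=-1/k^2$; see \cite{BPS,JP}.
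\end{proof}

\section{Criteria for positivity of canonical heights}
\label{sec:criteria}

In this section $X$ is any normal variety with an endomorphism $f$.

\begin{definition}
An eigenclass $D$ is \emph{generically positive} if it satisfies conclusions (a) and (b) of Theorem~\ref{thm:B}.
\end{definition}

An orbit has bounded degree, and the sign of $\hhat_D$ is constant along it. So if $D$ is generically positive, then $\hhat_D>0$ on every Zariski dense orbit. If $\psi$ is a surjective equivariant morphism and $\psi^*D'$ is an eigenclass, then generic positivity passes from $D'$ to $\psi^*D'$, and conversely when $\psi$ is generically finite.

Part (a) of the next lemma is the usual Northcott argument, cf.~\cite{Mat}, and part (b) is a small extension of \cite[Theorem~4]{KS1}.

\begin{lemma}
\label{lem:criteria}
Let $D$ be an eigenclass.
\begin{parts}
\Part{(a)} If $D\ne0$ is the class of a semiample line bundle $L$ with $f^*L\cong L^\lambda$, then $D$ is generically positive.
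\Part{(b)} If $X$ is an abelian variety and $D\ne0$ is nef, then $D$ is generically positive. Further, $\hhat_D\ge0$, and $\hhat_D(x)=0$ implies that $D$ is numerically trivial on $\overline{\Ocal_f(x)}$.
\Part{(c)} If $D$ is effective, then $\hhat_D\ge0$ on a nonempty open set.
\end{parts}
\end{lemma}

\begin{proof}
(a) Here $\hhat_D=h_L+O(1)$ by \cite{CS}, and $h_L$ is bounded below, so $\hhat_D\ge0$. A multiple of $L$ defines a nonconstant morphism. By Northcott's theorem, the zeros of bounded degree lie in finitely many of its fibers.

(b) Write $f$ as an isogeny $f_0$ followed by a translation. By \cite[Theorem~4 and Section~6]{KS1}, the form $\qhat_D$ is nonnegative, and its zero set is $B+X_{\mathrm{tors}}$ for an $f_0$-invariant abelian subvariety $B\subsetneq X$. The same theorem applied to $B$ shows that $D|_B\equiv0$.

The form $\qhat_D$ descends to $X/B$, where it vanishes only at torsion points. Since $\qhat_D\circ f_0=\lambda\qhat_D$ with $\lambda>1$, every fixed point of $f_0$ on $X/B$ is torsion. Thus $f_0-1$ is an isogeny of $X/B$, and there is a point $x_0$ with $f(x_0)\in x_0+B$. Using \eqref{eqn:neron} and~\eqref{eqn:upper}, we find that
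\[
  \hhat_D(x)=\lim_{n\to\infty}\lambda^{-n}\qhat_D\bigl(f^n(x)-x_0\bigr)
  =\qhat_D(x-x_0).
\]
So the zeros are the points of $x_0+B+X_{\mathrm{tors}}$. Those of bounded degree lie in finitely many cosets of $B$, because $X/B$ has finitely many torsion points of bounded degree. This applies in particular to the orbit of a zero.

(c) Let $U$ be the union of the complements of the supports of all effective representatives of $D$. We claim that $f(U)\subset U$. Let $x$ lie outside the support of a representative $\sum a_iE_i$, where $a_i>0$ and $E_i$ is an effective Cartier divisor. The map $f^*$ on $\Pic(X)\otimes\QQ$ is injective and is annihilated by a nonzero polynomial \cite[Section~4]{KS1}, so it is bijective. Hence a multiple of $E_i$ is the divisor of a section $s$ of some $f^*M$. As $X$ is normal, the characteristic polynomial of $s$ gives a relation
\[
  s^r+(f^*c_1)s^{r-1}+\dots+f^*c_r=0
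  \qquad\text{with $c_j\in H^0(X,M^j)$.}
\]
Since $s(x)\ne0$, some $c_j$ is nonzero at $f(x)$. A positive multiple $E_i'$ of its divisor satisfies $f^*E_i'\equiv E_i$. Then $\lambda\sum a_iE_i'$ represents $D$ and avoids $f(x)$, which proves the claim.

Finitely many of the complements cover $U$, so~\eqref{eqn:neron} gives $h_D\ge-C\sqrt{h_X}$ on $U$. We evaluate at $f^n(x)$ and use \eqref{eqn:eigen} and~\eqref{eqn:upper} to conclude that $\hhat_D\ge0$ on $U$.
\end{proof}

The decompositions that we construct will not consist of eigenclasses at first. The next lemma corrects this.

\begin{lemma}
\label{lem:average}
Let $D=D_1+D_2$ be an eigenclass, where $D_1\ne0$ is nef and $D_2$ is effective. Then some finite convex combination $\bar D_1$ of the classes $\lambda^{-n}(f^n)^*D_1$, $n\ge0$, is a nonzero nef class with $f^*\bar D_1=\lambda\bar D_1$. If $\bar D_1$ is generically positive, then so is $D$.
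\end{lemma}

\begin{proof}
Let $u=\lambda^{-1}f^*$. For all $n\in\ZZ$, the classes $u^nD_1$ and $u^nD_2$ are pseudoeffective with sum $D$, so they are bounded. Hence on the span of the $u^nD_1$, the closure of $\{u^n:n\ge0\}$ is a compact group $\Gamma$. Let $\bar D_1$ be the average of $\gamma D_1$ over $\gamma\in\Gamma$. It is fixed by $u$, and it lies in the relative interior of the convex hull of $\Gamma D_1$. A convex set and its closure have the same relative interior, so $\bar D_1$ is a finite convex combination $\sum c_nu^nD_1$. In particular, it is nef and nonzero.

The class $D-\bar D_1=\sum c_nu^nD_2$ is effective and is fixed by $u$. By Lemma~\ref{lem:criteria}(c), we have $\hhat_D\ge\hhat_{\bar D_1}$ on a nonempty open set.
\end{proof}

\section{Direct images of nef line bundles}
\label{sec:images}

\begin{lemma}
\label{lem:vanishing}
Let $p:Z\to S$ be a morphism from a normal variety to an abelian variety with $p_*\Ocal_Z=\Ocal_S$. Suppose that $Z$ has an int-amplified endomorphism $\eta$ that descends to $S$. Let $L$ be a nef and $p$-ample line bundle. Then for all large $m$, the sheaf $p_*L^m$ satisfies the hypothesis of Theorem~$\ref{thm:gv}$\textup{(a)}.
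\end{lemma}

\begin{proof}
The induced map $\eta_S$ is int-amplified, so its eigenvalues on $H^1$ have absolute value greater than $1$. It therefore has a fixed point, which we take as the origin. Then $\eta_S$ commutes with $[k]$. The base change $p_k:Z_k\to S$ of $p$ by $[k]$ has connected fibers, and the projection $\mu:Z_k\to Z$ is \'etale. So $Z_k$ is a normal variety, and $\eta_k=(\eta,\eta_S)$ is an endomorphism of it.

Take $m\ge1$ large enough that $R^jp_*L^m=0$ for $j>0$, and let $M$ be ample on $S$. The line bundle $L'=\mu^*L^m\otimes p_k^*M$ is ample, because $L$ is nef and $p$-ample. The trace splits $\Ocal_{Z_k}\to(\eta_k^n)_*\Ocal_{Z_k}$, so
\[
  H^i\bigl(S,[k]^*p_*L^m\otimes M\bigr)=H^i(Z_k,L')
  \hookrightarrow H^i\bigl(Z_k,(\eta_k^n)^*L'\bigr).
\]
Choose an ample class $H$ on $Z$ and numbers $\theta>1$ and $\epsilon>0$ such that $\eta^*H-\theta H$ and $L'-\epsilon\mu^*H$ are nef. Then $(\eta_k^n)^*L'-\epsilon\theta^n\mu^*H$ is nef. By Fujita's vanishing theorem, the last group is zero for $i>0$ and large $n$.
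\end{proof}

The next lemma is where the threshold $\sqrt{\delta_f}$ enters the geometry.

\begin{lemma}
\label{lem:torsion}
Let $p:Z\to S$ be a surjective morphism from a variety to an abelian variety, and let $\varphi$ and $g$ be endomorphisms with $p\circ\varphi=g\circ p$. Let $L$ be a $p$-generated line bundle such that
\[
  \varphi^*L\cong L^q\qquad\text{with}\quad q>\sqrt{\delta_g}.
\]
If $W_m=p_*L^m$ is homogeneous for every $m\ge0$, then $W_1$ is a direct sum of torsion line bundles.
\end{lemma}

\begin{proof}
Fix $n\ge1$. Pulling back $p^*W_1\to L$ by $\varphi^n$ gives a surjection $p^*(g^n)^*W_1\to L^{q^n}$. By Serre's finiteness theorem, $\bigoplus_kW_{q^nk}$ is a finitely generated module over $\Sym\bigl((g^n)^*W_1\bigr)$. So there is a $j_0$, depending on $n$, such that for all $k\ge j_0$ we have a surjection
\begin{equation}
  \label{eqn:finite}
  \bigoplus_{j=0}^{j_0}\Sym^{k-j}\bigl((g^n)^*W_1\bigr)\otimes W_{q^nj}
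  \longrightarrow W_{q^nk}.
\end{equation}
We use this twice.

First we show that the characters are torsion. Fix a norm on $\Pic^0(S)\otimes\RR$, and let $a(W)$ be the largest norm of a character of $W$. A character $\chi$ of $W_1$ gives a nonzero section of $L\otimes p^*\chi^{-1}$. Its powers are nonzero, since $Z$ is integral, so $\chi^m$ is a character of $W_m$. Hence~\eqref{eqn:finite} gives
\[
  q^nk\,a(W_1)\le a(W_{q^nk})\le k\,a\bigl((g^n)^*W_1\bigr)+O(1)
  \qquad\text{as $k\to\infty$.}
\]
The map $g^*$ on $\Pic^0(S)$ is annihilated by its characteristic polynomial on $H^1$, whose roots have absolute value at most $\sqrt{\delta_g}$. Therefore
\[
  q^na(W_1)\le a\bigl((g^n)^*W_1\bigr)
  =O\bigl((\sqrt{\delta_g}+\epsilon)^n\bigr).
\]
As $q>\sqrt{\delta_g}$, we get $a(W_1)=0$.

Next suppose that $W_1$ is not the direct sum of its characters. Then it contains a nonsplit extension $F$ of a character $\chi$ by itself. In characteristic zero, the $m$-th symmetric power of a Jordan block of size $2$ is a Jordan block of size $m+1$. Thus $\ell(\Sym^mF)=m$, and every nonzero homogeneous subbundle of $\Sym^mF$ contains $\chi^m$. The map $\Sym^mF\to W_m$ is nonzero on $\chi^m$, so it is injective. Now~\eqref{eqn:finite} gives
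\[
  q^nk\le\ell(W_{q^nk})\le k\,\ell(W_1)+O(1)
  \qquad\text{as $k\to\infty$.}
\]
So $q^n\le\ell(W_1)$ for every $n$, which is impossible since $q>1$.
\end{proof}

\section{Canonical heights for rational nef eigenclasses}
\label{sec:rational}

We begin with polarized maps. Here we allow arbitrary normal singularities, since we will apply the result to normalizations of orbit closures.

\begin{proposition}
\label{prop:polarized}
Let $\varphi$ be a $q$-polarized endomorphism of a normal variety $Z$. Let $L\not\equiv0$ be a nef line bundle with $\varphi^*L\cong L^q$ that is relatively ample for some morphism from $Z$ to an abelian variety. Then $L$ is generically positive.
\end{proposition}

\begin{proof}
The given morphism factors through the Albanese morphism $p:Z\to S$, so $L$ is $p$-ample. By Theorem~\ref{thm:structure}(a) and Lemma~\ref{lem:vanishing}, after replacing $L$ by a power we may assume that $L$ is $p$-generated and that Theorem~\ref{thm:gv}(a) applies to $W_m=p_*L^m$ for all $m\ge1$.

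Suppose first that every $V^0(W_m)$ is finite. Then every $W_m$ is homogeneous. Since $q>\sqrt q$, Lemma~\ref{lem:torsion} says that $W_1$ is a sum of torsion line bundles. Its pullback surjects onto $L$, so $L$ is semiample, and Lemma~\ref{lem:criteria}(a) applies.

Otherwise some $V^0(W_m)$ contains an irreducible curve. Multiplication of sections shows that
\[
  V^0(W_m)+V^0(W_{m'})\subset V^0(W_{m+m'}).
\]
A sum of sufficiently many copies of the curve is a coset of a nonzero abelian subvariety. So for a suitable $m$, the set $V^0(W_m)$ contains $P+\rho^*\Pic^0(S')$, where $\rho:S\to S'$ is a quotient with connected kernel and $\dim S'>0$. Let $r=\rho\circ p$ and $M=L^m\otimes p^*P$. Then $V^0(r_*M)=\Pic^0(S')$.

Let $H$ be ample on $S'$. Let $r_k:Z_k\to S'$ be the base change of $r$ by $[k]$, and let $\mu:Z_k\to Z$ be the projection, which is a connected \'etale cover. By Theorem~\ref{thm:gv}(b), for large $k$ the line bundle
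\[
  \mu^*M\otimes r_k^*H^{-1}\equiv\mu^*\bigl(mL-k^{-2}r^*H\bigr)
\]
has a nonzero section. Taking its norm, we see that $mL-k^{-2}r^*H$ is effective. Thus $L$ is the sum of an effective class and the pullback of a nonzero nef class on $S$. The averaged class in Lemma~\ref{lem:average} is again pulled back from $S$, so it is generically positive by Lemma~\ref{lem:criteria}(b). Hence so is $L$.
\end{proof}

Next we show that every rational nef eigenclass on a variety satisfying $(*)$ comes from the situation of Proposition~\ref{prop:polarized}.

\begin{proposition}
\label{prop:descent}
Let $\pi:\Xt\to A$ be as in Theorem~$\ref{thm:structure}$\textup{(d)}, let $f$ be an endomorphism of $\Xt$, and let $D\ne0$ be a rational nef eigenclass with eigenvalue $q$. Then there are a normal variety $Z$, a $q$-polarized endomorphism $\varphi$ of $Z$, and a surjective morphism $\psi:\Xt\to Z$ with $\psi\circ f=\varphi\circ\psi$, such that a positive multiple of $D$ is the pullback of a line bundle satisfying the hypotheses of Proposition~$\ref{prop:polarized}$.
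\end{proposition}

\begin{proof}
The eigenvalue $q$ is a rational algebraic integer, so $q\in\ZZ$. Let $g$ be the map induced on $A$, and let $L$ be a line bundle whose class is a positive multiple of $D$. Then $f^*L\otimes L^{-q}$ is pulled back from $\Pic^0(A)$. Since $q>\sqrt{\delta_g}$, the map $g^*-q$ is an isogeny of $\Pic^0(A)$. So after twisting $L$ we have $f^*L\cong L^q$.

\smallskip
\emph{Step 1. The direct images are nef vector bundles.}
The morphism $\pi$ is equidimensional and $\Xt$ is Cohen--Macaulay, so $\pi$ is flat. The higher direct images of $L^m$ vanish for $m\ge0$. Hence $V_m=\pi_*L^m$ is locally free and commutes with base change.

After replacing $L$ by a power, it is $\pi$-generated and is the pullback of a relatively ample line bundle, which we also call $L$, on the normal variety
\[
  Y=\operatorname{Proj}_A\bigoplus_{m\ge0}V_m.
\]
The morphism $p:Y\to A$ is flat. The contraction $\Xt\to Y$ corresponds to the face of $\overline{NE}(\Xt/A)$ on which $L$ vanishes. This face is fixed by $f$. As the cone is polyhedral, it is also fixed by an iterate of an int-amplified endomorphism of $\Xt$. Both maps therefore descend to $Y$. By Lemma~\ref{lem:vanishing} and Theorem~\ref{thm:gv}(a), after replacing $L$ by a further power, every $V_m$ is nef.

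\smallskip
\emph{Step 2. A polarized quotient of $A$.}
Let $e$ be the relative dimension of $p$, and let $N=p_*\bigl(c_1(L)^{e+1}\bigr)$. This is an integral nef class on $A$. Writing $f_Y$ for the map induced on $Y$, the projection formula gives
\[
  q^j\,g_*p_*\bigl(c_1(L)^j\bigr)=\deg(f_Y)\,p_*\bigl(c_1(L)^j\bigr).
\]
Taking $j=e$ shows that $\deg(f_Y)=q^e\deg(g)$. Taking $j=e+1$ then shows that $g^*N=qN$. As $N$ is nef and integral, it is the pullback of an ample rational class on a quotient $T=A/B$, where $B$ is an abelian subvariety determined by $N$. So $g$ induces a $q$-polarized endomorphism of $T$. We write $B_t\subset A$ for the fiber over $t\in T$.

We claim that $V_m|_{B_t}$ is homogeneous for all $m$ and $t$. Since $V_m$ is nef, it suffices to show that it has degree at most $0$ on the normalization $C$ of a general translate of any curve in $B$. The base change $Y_C$ is integral of dimension $e+1$, and on it $c_1(L)^{e+1}=N\cdot C=0$. If $V_m|_C$ had positive degree, then its first Harder--Narasimhan piece $U$ would be ample. For a point $c\in C$ and large $k$, the bundle $\Sym^kU\otimes\Ocal(-c)$ would be globally generated, so $kmL-F$ would be effective on $Y_C$, where $F$ is the fiber over $c$. Intersecting with $c_1(L)^e$ gives $F\cdot c_1(L)^e\le0$. This contradicts relative ampleness and proves the claim.

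\smallskip
\emph{Step 3. Only finitely many characters occur in the bundles $V_1|_{B_t}$.}
The set of pairs $(a,\chi)\in A\times\Pic^0(B)$ with $\Hom(V_1|_{a+B},\chi)\ne0$ is closed. If infinitely many characters occur, then there is a morphism $(a,\chi)$ from a smooth projective curve $C$ to this set with $\chi$ nonconstant. Let $\sigma:B\times C\to A$ be the map $(b,c)\mapsto b+a(c)$, and let $\Pcal$ be the pullback of the Poincar\'e bundle by $1\times\chi$. By generic base change, there is a nonzero homomorphism
\[
  \sigma^*V_1\longrightarrow\Pcal\otimes\mathrm{pr}_C^*M
\]
for some line bundle $M$ on $C$. Choose a polarization $u:\Pic^0(B)\to B$, and consider the curves
\[
  c\longmapsto\bigl(b+k\,u(\chi(c)),\,c\bigr)
  \qquad\text{for $b\in B$ and $k\in\ZZ$.}
\]
The degree of $\Pcal$ on such a curve is $k$ times a fixed nonzero number. We choose $k$ so that $\Pcal\otimes\mathrm{pr}_C^*M$ has negative degree, and then choose $b$ so that the homomorphism is nonzero on the curve. This contradicts the fact that $V_1$ is nef.

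\smallskip
\emph{Step 4. The line bundle $L$ is semiample over $T$.}
Periodic points are dense in $T$. If $t$ is a sufficiently general point of period $j$, then $\pi^{-1}(B_t)$ is integral, and we may apply Lemma~\ref{lem:torsion} to $f^j$ acting on $\pi^{-1}(B_t)\to B_t$. Indeed, the direct images are homogeneous by Step~2, and the dynamical degree on $B_t$ is at most $\delta_f^j<q^{2j}$. So $V_1|_{B_t}$ is a sum of torsion line bundles.

By Step~3, a single integer $k$ kills all of the torsion characters that arise. Then $[k]^*V_1$ is trivial on a dense set of fibers of $A\to T$. By semicontinuity, on every fiber it is a homogeneous bundle whose space of sections has dimension at least its rank, so it is trivial. By Grauert's theorem, $[k]^*V_1$ is pulled back from $T$. Thus $L$ becomes relatively generated over $T$ on the finite \'etale cover of $\Xt$ obtained from $[k]$. Taking norms of sections, we find that $L$ is semiample over $T$.

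Let $\psi:\Xt\to Z$ be the resulting contraction over $T$. After replacing $L$ by a power, $L=\psi^*L_Z$ with $L_Z$ nef and ample over $T$. The contracted curves are the $L$-trivial curves in the fibers over $T$, so $f$ descends to an endomorphism $\varphi$ of $Z$, and $\varphi^*L_Z\cong L_Z^q$. Finally, the sum of $L_Z$ and a large multiple of the pullback of the ample class on $T$ from Step~2 is an ample class with eigenvalue $q$.
\end{proof}

Propositions~\ref{prop:polarized} and~\ref{prop:descent}, together with Theorem~\ref{thm:structure}(d), prove Theorem~\ref{thm:B} when $D$ is a rational class.

\begin{proof}[Proof of Theorem $\ref{thm:C}$]
If $D$ is numerically trivial on $\overline{\Ocal_f(x)}$, then $\hhat_D(x)=0$, by~\eqref{eqn:upper} and by~\eqref{eqn:neron} applied to the normalizations of the components. It remains to prove that $\hhat_D(x)>0$ otherwise.

Since $f^*D=\lambda D$, the class $D$ is numerically trivial on a closed set if and only if it is so on the image of that set under $f$. We may therefore replace $f$ by an iterate, and $x$ by any point of its orbit. We may also lift to $\Xt$, and we may pass to an equivariant image from which $D$ is pulled back.

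Suppose that no positive power of $\lambda$ is an integer. An iterate of $f$ fixes every extremal ray of $\overline{NE}(\Xt/A)$ and acts on each by an integer. Hence $D$ vanishes on these rays, so it is pulled back from $A$. Lemma~\ref{lem:criteria}(b) now applies.

Suppose that $D$ is rational. By Proposition~\ref{prop:descent}, we may assume that we are in the situation $(Z,\varphi,L)$ of Proposition~\ref{prop:polarized}. Among the closures of the sets $\{\varphi^{j+kn}(x):n\ge0\}$, for $j\ge0$ and $k\ge1$, choose a minimal one $Z'$. By minimality, $Z'$ is irreducible and $\varphi^k(Z')=Z'$. The orbit closure of $x$ is the union of a finite set and the varieties $\varphi^i(Z')$ for $0\le i<k$, so $L|_{Z'}\not\equiv0$.

The normalization of $Z'$, with the lift of $\varphi^k$ and the pullback of $L$, again satisfies the hypotheses of Proposition~\ref{prop:polarized}. A point above $\varphi^j(x)$ has a Zariski dense orbit, so its canonical height is positive. Hence $\hhat_D(x)>0$.
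\end{proof}

\section{Canonical heights for real nef eigenclasses}
\label{sec:real}

The idea is to add multiples of $K_X$ to $D$ until it descends along an extremal contraction. This can only decrease the canonical height on an open set, because $-K_X$ is effective. If nothing is left of $D$, then $D$ was proportional to the rational class $-K_X$.

\begin{proof}[Proof of Theorem $\ref{thm:B}$]
We use induction on the dimension of $X$, and for fixed dimension on its Picard number.

Suppose that $K_X$ is nef. Then $K_X\equiv0$ by Theorem~\ref{thm:structure}(b), so $K_{\Xt}\equiv0$. Since $-K_{\Xt}$ is big over $A$, the morphism $\pi$ is birational. As $A$ is smooth and $K_{\Xt}\equiv0$, it has no exceptional divisor, so it is an isomorphism. Lemma~\ref{lem:criteria}(b) gives the result.

Otherwise, let $R_1,\dots,R_s$ be generators of the $K_X$-negative extremal rays, and replace $f$ by an iterate as in Theorem~\ref{thm:structure}(c). Set
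\[
  t=\min_i\frac{D\cdot R_i}{-K_X\cdot R_i}\ge0,
\]
and let $R$ be a generator at which the minimum is attained. By the cone theorem, the class $D_1=D+tK_X$ is nef. It satisfies $D_1\cdot R=0$.

If $D_1=0$, then $D$ is a positive multiple of $-K_X$, and we have treated this case in Section~\ref{sec:rational}. If $D_1\ne0$, we apply Lemma~\ref{lem:average} to
\[
  D=D_1+t(-K_X).
\]
It then suffices to prove that $\bar D_1$ is generically positive. Since $f$ fixes the ray of $R$, we have $\bar D_1\cdot R=0$. So $\bar D_1$ is the pullback of a nonzero nef eigenclass $D'$ under the contraction $X\to X'$ of this ray.

If the contraction is divisorial or is a Mori fiber space, then $X'$ is $\QQ$-factorial and klt, and it satisfies $(*)$ by Theorem~\ref{thm:structure}(a,c). The induction hypothesis applies to $D'$. If the contraction is small, let $X^+\to X'$ be its flip. Then $X^+$ satisfies $(*)$, and $D'$ is generically positive if and only if its pullback to $X^+$ is. In this case we repeat the argument on $X^+$.

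It remains to see that we cannot perform infinitely many flips
\[
  X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots.
\]
Let $\Xt_i$ be the normalization of $X_i$ in the function field of $\Xt$. It is klt and is isomorphic to $\Xt$ in codimension one. Since it has rational singularities, its rational map to $A$ is a morphism. A small $\QQ$-factorialization of $\Xt$ is of Fano type over $A$, hence is a Mori dream space over $A$ \cite{BCHM}. So only finitely many birational models $\Xt_i$ occur, and hence only finitely many models $X_i$. But a sequence of flips never repeats a model, since discrepancies increase. This completes the proof.
\end{proof}

\section{An application to arithmetic degrees}
\label{sec:degrees}

\begin{proof}[Proof of Theorem $\ref{thm:A}$]
To ease notation, let $\delta=\delta_f$ and $\ell=\ell_f$. Fix $\theta$ with $\delta^{-1/2}<\theta<1$, and fix a point $x$. By \eqref{eqn:neron} and~\eqref{eqn:upper}, a numerically trivial divisor has height $O(\theta^n\delta^n)$ at $f^n(x)$.

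Choose a basis of $N^1(X)$ that contains an ample class $H$. Let $\mathbf v_n$ be the vector of corresponding heights of $f^n(x)$, and let $\Lambda$ be the matrix that expresses the pullbacks of the basis elements in the basis. Then $\mathbf v_{n+1}=\Lambda\mathbf v_n+O(\theta^n\delta^n)$, so
\[
  \|\mathbf v_n\|\ll\|\Lambda^n\|
  +\sum_{j=0}^{n-1}\|\Lambda^{n-1-j}\|\,\theta^j\delta^j
  \ll n^\ell\delta^n.
\]
This is the upper bound.

For the lower bound, let $E$ be the component of $H$ in the generalized $\delta$-eigenspace of $f^*$, and set
\[
  E_k=(f^*-\delta)^{\ell-k}E\qquad\text{for $0\le k\le\ell$.}
\]
With $E_{-1}=0$, these classes satisfy the Jordan relations $f^*E_k=\delta E_k+E_{k-1}$. The nef classes $n^{-\ell}\delta^{-n}(f^n)^*H$ are bounded away from zero, because $H$ is in the interior of the nef cone. By the Jordan normal form, their Ces\`aro means tend to $E_0/(\ell!\,\delta^\ell)$. Hence $D=E_0$ is a nonzero nef eigenclass with eigenvalue $\delta$.

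Let $Z_d$ be the Zariski closure of the set of points of degree at most $d$ with $\hhat_D\le0$. Then $f(Z_d)\subset Z_d$, and $Z_d\ne X$ by Theorem~\ref{thm:B}. Let $x\notin Z_d$ have degree at most $d$, and put
\[
  a_k(n)=\delta^{-n}h_{E_k}\bigl(f^n(x)\bigr).
\]
As in the construction of Jordan block heights in~\cite{KS1}, we have
\[
  a_k(n+1)=a_k(n)+\delta^{-1}a_{k-1}(n)+O(\theta^n).
\]
Since $a_0(n)\to\hhat_D(x)$, induction on $k$ gives
\[
  \lim_{n\to\infty}\frac{a_\ell(n)}{n^\ell}
  =\frac{\hhat_D(x)}{\ell!\,\delta^\ell}>0.
\]
As $|h_{E_\ell}|\ll h_X$, this proves the lower bound.

Parts (b) and (c) of Conjecture~\ref{conj:main} follow at once. A Zariski dense orbit has degree bounded by some $d$ and is not contained in $Z_d$, which gives part~(a).
\end{proof}

\section{An example at the critical eigenvalue}
\label{sec:example}

We show that Theorems~\ref{thm:B} and~\ref{thm:C} fail when $\lambda=\sqrt{\delta_f}$. The point below is a deficient point in the sense of~\cite{JR}, and the vanishing of its height is due to Bertrand~\cite{Ber}. We give a dynamical proof.

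Let $E$ be the elliptic curve $y^2=x^3-x$, with complex multiplication $\iota$ satisfying $\iota^2=-1$. Let $\Pcal$ be the rigidified Poincar\'e bundle on $E\times E$, and let $\Dcal$ be the sum of the zero and infinity sections of $\PP(\Ocal\oplus\Pcal)$. The isomorphisms
\[
  ([2]\times1)^*\Pcal\cong\Pcal^2\cong(1\times[2])^*\Pcal
\]
give commuting endomorphisms $F_1$ and $F_2$ of $\PP(\Ocal\oplus\Pcal)$ that square the fiber coordinate. They satisfy $F_i^*\Dcal=2\Dcal$. Since they commute, they have the same canonical height $\hhat_{\Dcal}=h_{\Dcal}+O(1)$.

The pullback of $\Pcal$ by $b\mapsto(\iota b,b)$ is symmetric, and it has degree $0$ because $\iota$ has trace $0$. So its square, which is the pullback by $b\mapsto(2\iota b,b)$, is trivial. Let $s(b)$ be the nowhere vanishing section with $s(0)=1$. The sections $F_1F_2\bigl(s(b)\bigr)$ and $s(2b)$ trivialize the same line bundle on $E$ and agree at $0$, so they are equal. Thus the curve $s(E)$ is invariant under $F_1F_2$. It is disjoint from $\Dcal$, so $\hhat_{\Dcal}$ is bounded on it. As $\hhat_{\Dcal}\circ F_1F_2=4\hhat_{\Dcal}$, we conclude that $\hhat_{\Dcal}=0$ on $s(E)$.

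Now fix a nontorsion point $b$. Let $P$ be the restriction of $\Pcal$ to $E\times\{b\}$, and set
\[
  X=\PP(\Ocal\oplus P),\qquad f=F_1|_X,\qquad D=\Dcal|_X,\qquad x=s(b).
\]
If $\Phi$ is a fiber of $X\to E$, then $D$ and $\Phi$ span the nef cone, with $f^*D=2D$ and $f^*\Phi\equiv4\Phi$. So $f$ is int-amplified, $\lambda=2=\sqrt{\delta_f}$, and $\hhat_D(x)=0$.

Finally, the orbit of $x$ is Zariski dense. It avoids $D$ and has infinite image in $E$. If it were not dense, then its closure would contain an irreducible curve $C\not\subset D$ dominating $E$, with $f^k(C)=C$ for some $k\ge1$. The map $f^k|_C$ has degree $4^k$, so
\[
  2^kD\cdot C=(f^k)^*D\cdot C=4^kD\cdot C.
\]
Hence $C$ is disjoint from $D$. The pullback of $P$ to $C$ is then trivial, so $P$ is torsion, contrary to the choice of $b$.

\end{document}
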